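\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\step}[1]{\par\medskip\noindent\emph{#1}}

\begin{document}

\title{\bfseries Dissections of Euclidean, Spherical and Hyperbolic Polytopes into Orthoschemes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every polytope in a Euclidean, spherical or hyperbolic space of any dimension can be dissected into finitely many orthoschemes. This answers a question of Hadwiger from 1956.
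\end{abstract}

\section{Introduction and main result}

\subsection{Introduction}
In a $d$-dimensional space of constant curvature, a simplex $[p_0,\ldots,p_d]$ is called an \emph{orthoscheme} if, for every $0<k<d$, the subspace spanned by $p_0,\ldots,p_k$ is orthogonal to the subspace spanned by $p_k,\ldots,p_d$. In Euclidean space this says that the $d$ edges of the path $p_0p_1\ldots p_d$ are mutually perpendicular. A \emph{dissection} of a polytope is a representation of it as a finite union of polytopes with pairwise disjoint interiors.

Simple formulas for non-Euclidean volumes are available for special families of simplices. Kabluchko and Schange~\cite{KS1} found a one-dimensional integral for the volume of regular and orthocentric simplices in every dimension; see also~\cite{KS2}. For a polytope without special structure, the standard method goes back to Lobachevsky and Schl\"afli and consists in a reduction to orthoschemes; see~\cite{BH,Coxeter,Vinberg}. The volumes of odd-dimensional orthoschemes were expressed through multiple polylogarithms by Rudenko~\cite{Rudenko}.

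To carry out the reduction, one drops perpendiculars from an interior point to the facets, from their feet to the faces of the next lower dimension, and so on. If one starts from the centre of a regular simplex, all feet stay inside their faces, and the result is a dissection into $(d+1)!$ orthoschemes. In general some feet fall outside, and the polytope is only represented as a \emph{signed} sum of orthoschemes. Hadwiger~\cite{Hadwiger} asked in 1956 whether the signs can be avoided, that is, whether every Euclidean simplex can be dissected into finitely many orthoschemes. The affirmative answer is known as Hadwiger's conjecture on orthoschemes.

The conjecture is trivial for $d=2$. Lenhard~\cite{Lenhard} proved it for $d=3$, and non-Euclidean tetrahedra were treated by B\"ohm~\cite{Bohm}. The case $d=4$ was settled by Charsischwili and, with fewer pieces, by Tschirpke~\cite{T1}, who also proved the case $d=5$ in~\cite{T2}. We refer to~\cite{BKKS} for a survey and for the role of such dissections in numerical analysis. To our knowledge, the existence of a finite dissection has been open in every dimension $d\geq 6$.

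\subsection{Dissections into orthoschemes}
We answer Hadwiger's question in all dimensions and in all three geometries.

\begin{theorem}[Dissection into orthoschemes]\label{theo:intro}
Let $d\geq 2$.
\begin{itemize}
\item[(a)] Every compact polytope in the $d$-dimensional Euclidean, spherical or hyperbolic space can be dissected into finitely many orthoschemes.
\item[(b)] Every $d$-dimensional hyperbolic polytope of finite volume can be dissected into finitely many orthoschemes, each having at most one ideal vertex.
\end{itemize}
\end{theorem}

As in Hadwiger's question, the pieces need not meet face to face. The known proofs for $d\leq 5$ also bound the number of pieces of a Euclidean simplex in terms of $d$ alone, and the conjecture is often quoted with this additional requirement. We do not prove such a bound. Ours depends on $d$ and on the ratio of the diameter to the inradius; see Corollary~\ref{cor:euclid}.

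The proof is by induction on $d$. Products of polytopes of lower dimension can be dissected by the induction hypothesis. We strengthen this hypothesis so that it also covers small perturbations of products, and then cut an arbitrary simple polytope into perturbed products and thin pyramids. The strengthened statement, Theorem~\ref{theo:main}, is our main result.

Some ingredients have well-known predecessors. Lemma~\ref{lem:flags} is the classical construction described above. Fine subdivisions in general position with respect to a plane field occur in Thurston's jiggling lemma~\cite{Thurston}. The Lov\'asz local lemma was used to keep a mesh uniformly non-degenerate by Boissonnat, Dyer and Ghosh~\cite{BDG}.

\section{Notation and facts about orthoschemes}

\paragraph{Basic notation.}
We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the Euclidean scalar product and norm. Inequalities between vectors are understood coordinatewise, and $\R^m_+=\{y\in\R^m:y\geq0\}$. A \emph{polytope} is the convex hull of a finite set and is assumed to have non-empty interior. Its faces are non-empty and include the polytope itself. Every polytope can be triangulated without new vertices.

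\paragraph{Klein model.}
For $\kappa\in\R$, equip $\BB^d(\kappa)=\{x\in\R^d:1+\kappa\|x\|^2>0\}$ with the metric
\begin{equation}\label{eq:klein}
\frac{(1+\kappa\|x\|^2)\|\dd x\|^2-\kappa\langle x,\dd x\rangle^2}{(1+\kappa\|x\|^2)^2}
\end{equation}
of curvature $\kappa$; see~\cite{KS1,Ratcliffe}. For $\kappa\neq0$, this space is the central projection of an open hemisphere or of a hyperboloid in $\R^{d+1}$. Its geodesics are straight lines, so its polytopes are ordinary polytopes. For $\kappa<0$, polytopes of finite volume may in addition have \emph{ideal} vertices on the boundary of $\BB^d(\kappa)$. A spherical polytope which is not contained in an open hemisphere can be cut along the coordinate hyperplanes into pieces that are. Hence we may work in $\BB^d(\kappa)$ throughout.

\paragraph{Centred polytopes.}
A polytope $P\subseteq\BB^d(\kappa)$ is \emph{centred} if there is a point $c\in P$, called a \emph{centre}, such that on every face $F$ the distance from $c$ attains its minimum at a point $c_F$ of the relative interior of $F$. For $\kappa=0$ this means that the orthogonal projection of $c$ to the affine hull of $F$ lies in the relative interior of $F$.

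\begin{lemma}\label{lem:flags}
Let $P\subseteq\BB^d(\kappa)$ be centred. If $\kappa>0$, assume that its diameter is less than $\pi/(2\sqrt\kappa)$. Then the simplices $[c_{F_0},\ldots,c_{F_d}]$, where $F_0\subset\ldots\subset F_d=P$ runs through the complete flags of faces, are orthoschemes and form a dissection of $P$.
\end{lemma}
\begin{proof}
These simplices form a barycentric subdivision of $P$. The segment from $c$ to $c_F$ is perpendicular to $F$. Thus, for $\kappa\neq 0$ and on the sphere or hyperboloid, $c_F$ is a non-zero multiple of the orthogonal projection of $c$ to the linear span of $F$. For $\kappa=0$ it is the projection to the affine hull. Orthogonal projections to nested subspaces compose, so $c_{F_j}$ projects to $c_{F_k}$ (up to a scalar, if $\kappa\neq0$) for all $j\geq k$. Therefore the subspace spanned by $c_{F_k},\ldots,c_{F_d}$ is orthogonal to the subspace spanned by $F_k$. The latter is spanned by $c_{F_0},\ldots,c_{F_k}$.
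\end{proof}

\begin{lemma}\label{lem:examples}
The following Euclidean polytopes are centred: segments, orthogonal products of centred polytopes, triangles, right trapezoids (including rectangles), and orthoschemes.
\end{lemma}
\begin{proof}
The claim is clear for segments and products, hence for rectangles. For a triangle take the incentre. For a trapezoid with vertices $(0,0)$, $(a,0)$, $(a,h')$, $(0,h)$, where $0<h<h'$, take a point close to $(0,h)$ on the bisector of the angle at this vertex.

In suitable Cartesian coordinates, an orthoscheme is given by $u_0\geq u_1\geq\ldots\geq u_{d+1}$, where $u_0=1$, $u_{d+1}=0$, and $u_i=x_i/a_i$ with $a_i>0$ for $1\leq i\leq d$. A face corresponds to a partition of $\{0,\ldots,d+1\}$ into at least two blocks of consecutive indices, on each of which the $u_i$ are equal. Projection to its affine hull replaces the $u_i$ by $1$ in the first block, by $0$ in the last block, and by their mean with weights $a_i^2$ in every other block. For an interior point the resulting values decrease strictly from block to block. So every interior point is a centre.
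\end{proof}

\begin{lemma}[Thin pyramids]\label{lem:needle}
Let $O\subseteq\R^{d-1}$ be a centred simplex, let $O_n$ be simplices whose vertices converge to those of $O$, and let $H_n\to\infty$. Then the pyramid in $\R\times\R^{d-1}$ with base $\{0\}\times O_n$ and apex $(-H_n,0)$ is centred for all large $n$.
\end{lemma}
\begin{proof}
Let $\beta_i$ and $\beta_{n,i}$, $1\leq i\leq d$, be the barycentric coordinates of $O$ and $O_n$. The pyramid consists of the points $(t,x)$ with $t\leq0$ and
$$
b_{n,i}(t,x):=\beta_{n,i}(x)+t\beta_{n,i}(0)/H_n\geq0,\qquad 1\leq i\leq d.
$$
As $n\to\infty$, the affine function $b_{n,i}$ converges to $\beta_i(x)$. Let $c$ be a centre of $O$. We show that $(-1,c)$ is a centre of the pyramid.

There is nothing to check for the apex. Any other face comes from a face $G$ of $O$, and either lies in the base or contains the apex. Its affine hull is defined by $b_{n,i}=0$ for all $i$ such that $\beta_i$ vanishes on $G$, together with $t=0$ in the first case. The limiting equations have linearly independent gradients. Hence the projection of $(-1,c)$ converges to $(0,c_G)$ in the first case and to $(-1,c_G)$ in the second. The limits of the remaining inequalities are strict at this point, so these inequalities are strict at the projection for large $n$.
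\end{proof}

\section{Main result}

\subsection{The setting: Robust systems of inequalities}
We need dissections which persist when the facets of a polytope are moved, even after the polytope has been multiplied by a further factor. To obtain them, we describe the pieces by inequalities between the facet functions of the polytope.

\begin{definition}[Systems]
A \emph{system} on a Euclidean space $E$ is an affine map $f=(f_1,\ldots,f_m):E\to\R^m$ such that no vector $u\neq0$ satisfies $\langle\nabla f_j,u\rangle\geq0$ for all $j$. Put $P(f)=\{x\in E:f(x)\geq0\}$. The system is \emph{regular} if, at every point of $P(f)$, the coordinates $f_j$ vanishing there have linearly independent gradients. It is \emph{centred} if it is regular and $P(f)$ is empty or centred.
\end{definition}

A system is an injective map, and $P(f)$ is compact. If $f$ is regular, then $P(f)$ is either empty or a simple polytope with interior $\{f>0\}$. Convergence of systems means convergence of their coefficients, with $E$ and $m$ fixed.

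\begin{lemma}\label{lem:stable}
Let $f$ be a regular system and let $f^{(n)}\to f$ be affine maps. For large $n$, the map $f^{(n)}$ is a regular system, and $P(f^{(n)})$ has the same face structure as $P(f)$. If $f$ is centred, then so is $f^{(n)}$. In that case a centre $c$ of $P(f)$ is also a centre of $P(f^{(n)})$, and the points $c_F$ converge.
\end{lemma}
\begin{proof}
There is $a>0$ with $\min_j\langle\nabla f_j,u\rangle\leq-a\|u\|$ for all $u$. The same holds for $f^{(n)}$ with $a/2$. So $f^{(n)}$ is a system and the sets $P(f^{(n)})$ are uniformly bounded.

Call $I\subseteq\{1,\ldots,m\}$ \emph{active} for $f$ if at some point $f_i=0$ for $i\in I$ and $f_j>0$ for $j\notin I$. Suppose that $I$ is active for infinitely many $f^{(n)}$. Passing to a limit gives a point of $P(f)$ where all $f_i$, $i\in I$, vanish. By regularity their gradients are independent, and a small displacement of the point shows that $I$ is active for $f$. Conversely, let $I$ be active for $f$. Then the subspaces $\{f_i^{(n)}=0,\ i\in I\}$ converge to $\{f_i=0,\ i\in I\}$, so $I$ is active for $f^{(n)}$ when $n$ is large. Thus the active sets eventually coincide, which gives the claims on regularity and faces. The projections of $c$ to these subspaces converge, and strict inequalities persist.
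\end{proof}

\begin{definition}[Patterns and robust systems]\label{def:robust}
A \emph{pattern} in $\R^m$ is a finite family of affine maps $T_a:\R^m\to\R^{m_a}$ such that the union of the sets $\{T_a\geq0\}$ is $\R^m_+$ and the sets $\{T_a>0\}$ are pairwise disjoint. Maps with $\{T_a\geq0\}=\varnothing$ are always discarded. A regular system $f:E\to\R^m$ is \emph{robust} if there is a pattern $(T_a)$ such that all $T_a\circ f$ are centred.
\end{definition}

Note that $T_a\circ f$ is automatically a system, because the recession cone of the non-empty polyhedron $\{T_a\geq 0\}$ lies in $\R^m_+$. Centred systems, in particular systems with $P(f)=\varnothing$, are robust: take the pattern consisting of the identity.

\begin{lemma}\label{lem:properties}
Robust systems have the following properties.
\begin{itemize}
\item[(a)] If $f$ is robust, then $P(f)$ can be dissected into finitely many orthoschemes. If $f^{(n)}\to f$, then for large $n$ the system $f^{(n)}$ is robust, and $P(f^{(n)})$ can be dissected into the same number of orthoschemes, with vertices converging to those in the dissection of $P(f)$.
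\item[(b)] If $f'$ and $f''$ are robust systems on $E'$ and $E''$, then $(x',x'')\mapsto(f'(x'),f''(x''))$ is a robust system on the orthogonal product $E'\times E''$.
\item[(c)] If $f$ is regular and all $T_a\circ f$ are robust for some pattern $(T_a)$, then $f$ is robust.
\item[(d)] Robustness is preserved by similarities of $E$, by permuting the coordinates of $f$ or multiplying them by positive constants, and by appending an affine function which is positive on $P(f)$.
\end{itemize}
\end{lemma}
\begin{proof}
(a) Let $(T_a)$ be as in Definition~\ref{def:robust}. By Lemma~\ref{lem:stable}, the systems $T_a\circ f^{(n)}$ are centred for large $n$. Their non-empty polytopes cover $P(f^{(n)})$ and have the pairwise disjoint interiors $\{T_a\circ f^{(n)}>0\}$. The same is true for $f$. Apply Lemma~\ref{lem:flags} to each piece, with a centre independent of $n$.

(b) Take the products of the maps in the two patterns and use Lemma~\ref{lem:examples}.

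(c) Choose a pattern $(T_{ab})_b$ for each $T_a\circ f$. The sets $\{T_{ab}\circ T_a\geq0\}$ have union $\R^m_+$. The set $\{T_{ab}>0\}$ is open and contained in $\R_+^{m_a}$. Hence $T_{ab}(T_ay)>0$ implies $T_ay>0$, which determines first $a$ and then $b$. So the maps $T_{ab}\circ T_a$ form a pattern, and it has the required property.

(d) For the last claim use the pattern $(y,y_{m+1})\mapsto(T_ay,y_{m+1})$. The other claims are immediate.
\end{proof}

It is enough to construct a pattern near the image of $P(f)$.

\begin{lemma}\label{lem:local}
Let $f:\R^d\to\R^m$ be a regular system, and let $(T_a)$ be a finite family of affine maps with $\{T_a\geq0\}\subseteq\R^m_+$ such that all $T_a\circ f$ are robust. Suppose that $f(P(f))$ has a neighbourhood $U$ in $\R^m_+$ which is covered by the sets $\{T_a\geq0\}$ and in which the sets $\{T_a>0\}$ are pairwise disjoint. Then $f$ is robust.
\end{lemma}
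\begin{proof}
Let $Y=(Y_1,\ldots,Y_{m-d})$ be an affine map with zero set $f(\R^d)$. The sets
$$
Q_\delta=\{y\in\R_+^m:|Y_k(y)|\leq\delta\text{ for all }k\}
$$
are compact, since $f$ is a system, and decrease to $f(P(f))$ as $\delta\downarrow0$. Choose $\delta>0$ with $Q_\delta\subseteq U$. Append the functions $\delta\pm Y_k$ to every $T_a$. For each $k$ and each $\varepsilon\in\{-1,1\}$, add to the family the map with coordinates $y$, $\varepsilon Y_k-\delta$, and $\delta\pm Y_j$ for $j<k$. The result is a pattern. After composition with $f$, the appended functions equal $\delta$, and each added map has a coordinate equal to $-\delta$. The claim follows from Lemma~\ref{lem:properties}\,(c) and~(d).
\end{proof}

\subsection{Statement of the main result: Regular systems are robust}

\begin{theorem}[Robust dissection]\label{theo:main}
For every $d\geq1$, every regular system on $\R^d$ is robust.
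\end{theorem}

We postpone the proof to Section~\ref{sec:proof} and first deduce three corollaries. Together they give Theorem~\ref{theo:intro}.

\begin{corollary}[Euclidean polytopes]\label{cor:euclid}
Every polytope in $\R^d$ can be dissected into finitely many orthoschemes. For every $R>0$ there is a number $N(d,R)$ such that at most $N(d,R)$ orthoschemes are needed for any simplex whose diameter is at most $R$ times its inradius.
\end{corollary}
\begin{proof}
It suffices to consider simplices. The barycentric coordinates of a simplex form a regular system. By Theorem~\ref{theo:main} and Lemma~\ref{lem:properties}\,(a), the least number of orthoschemes needed is finite and locally bounded. Up to similarity, the simplices in the second claim form a compact family.
\end{proof}

\begin{corollary}[Compact non-Euclidean polytopes]\label{cor:curved}
For every $\kappa\in\R$, every polytope contained in $\BB^d(\kappa)$ can be dissected into finitely many orthoschemes.
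\end{corollary}
\begin{proof}
Let $\Delta\subseteq\BB^d(\kappa)$ be a simplex, viewed as an affine image of $\{1\geq u_1\geq\ldots\geq u_d\geq0\}$. Cut it along the hyperplanes $nu_i\in\mathbb Z$ and $n(u_i-u_j)\in\mathbb Z$. This gives Freudenthal's subdivision~\cite{Freudenthal} into simplices $x+D/n$, where $x\in\Delta$ and $D$ belongs to a finite list independent of $n$. We claim that for large $n$ all these simplices can be dissected into orthoschemes.

Otherwise there are a fixed $D$ and, along a subsequence, points $x_n\to x\in\Delta$ such that $x_n+D/n$ has no such dissection. Let $g_x$ be the scalar product given by~\eqref{eq:klein} at $x$. By Corollary~\ref{cor:euclid}, $D$ can be dissected into simplices $O_1,\ldots,O_N$ which are orthoschemes for $g_x$. They are centred for $g_x$ by Lemma~\ref{lem:examples}. Since geodesics are straight and the metric is continuous,
$$
n\operatorname{dist}(x_n+\xi/n,\,x_n+\eta/n)\longrightarrow\sqrt{g_x(\xi-\eta,\xi-\eta)}
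$$
uniformly in $\xi,\eta\in D$. Fix a centre $c$ of $O_i$ and a face $F$ of $O_i$. Any minimizers on $F$ of the rescaled distances from $c$ converge to the unique minimizer $c_F$ of the limit. Hence they eventually lie in the relative interior of $F$. Thus all $x_n+O_i/n$ are centred for large $n$, and Lemma~\ref{lem:flags} gives a contradiction.
\end{proof}

\begin{corollary}[Polytopes with ideal vertices]
For $d\geq2$, every $d$-dimensional hyperbolic polytope of finite volume can be dissected into finitely many orthoschemes with at most one ideal vertex each.
\end{corollary}
\begin{proof}
We prove this for a simplex $\Delta$ by induction on the number of its ideal vertices. If there are none, use Corollary~\ref{cor:curved}. Otherwise place one of them at $\infty$ in the upper half-space model. Then $\Delta$ consists of the points which lie over a Euclidean simplex $L\subseteq\R^{d-1}$ and above a hemisphere. Dissect $L$ into orthoschemes by Corollary~\ref{cor:euclid}, and let $O=[q_0,\ldots,q_{d-1}]$ be one of them. Take a hemisphere $\Sigma$ with centre $q_0$, so large that over $O$ it lies strictly above the first one. Let $p_i\in\Sigma$ be the point over $q_i$.

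The simplex $[\infty,p_0,\ldots,p_{d-1}]$ is an orthoscheme. Indeed, for $0\leq k\leq d-2$ the vectors $q_j-q_k$, $j>k$, are orthogonal to the affine hull of $q_0,\ldots,q_k$. They are therefore tangent to $\Sigma$ at $p_k$, and they span the tangent space at $p_k$ of the subspace through $p_k,\ldots,p_{d-1}$. They are also orthogonal to the vertical subspace through $\infty,p_0,\ldots,p_k$.

The part of $\Delta$ over $O$ and below $\Sigma$ is a convex polytope with fewer ideal vertices than $\Delta$. Triangulate it without new vertices and apply the induction hypothesis.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\subsection{Outline of the proof}
We argue by induction on $d$. The cases $d\leq2$ are treated in Section~\ref{subsec:plane}. For $d\geq3$ and a regular system $f$, there are four steps.
\begin{enumerate}[itemsep=0pt,label=(\arabic*)]
\item Away from the vertices of $P(f)$, construct a field of symmetric operators which is nowhere scalar and has the facet normals as eigenvectors; see Section~\ref{subsec:field}.
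\item Cover $P(f)$ by small boxes whose edges are eigenvectors of this field and by thin pyramids at the vertices. Cut the overlaps into convex cells; see Section~\ref{subsec:bricks}.
\item Show that $f$ is robust if all cells can be dissected in a suitable way; see Section~\ref{subsec:assembly}.
\item Choose the walls at random. On a small scale the cells become products, to which the induction hypothesis applies; see Section~\ref{subsec:random}. The local lemma then gives a choice which works everywhere; see Section~\ref{subsec:end}.
\end{enumerate}

\subsection{Dimensions one and two}\label{subsec:plane}

\begin{proposition}\label{prop:plane}
Every regular system on $\R$ or $\R^2$ is robust.
\end{proposition}
\begin{proof}
On $\R$, every regular system is centred. Let $f$ be a regular system on $\R^2$ with $P(f)\neq\varnothing$. Consider a line which meets the interior of $P(f)$ and contains at most one of its vertices. We claim that cutting along this line is realized by a pattern and produces two regular systems.

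If the line contains no vertex, write it as $\{g\circ f=0\}$ with $g$ affine, and use the two maps $y\mapsto(y,\pm g(y))$. If it contains the vertex $\{f_1=f_2=0\}$, write it as $\{f_1=\lambda f_2\}$ with $\lambda>0$, and use the maps
$$
y\mapsto(y_1-\lambda y_2,\,y_2,\,y_3,\ldots,y_m),\qquad
y\mapsto(y_1,\,\lambda y_2-y_1,\,y_3,\ldots,y_m).
$$
In both cases exactly two coordinates, with independent gradients, vanish at each vertex of each piece. This proves the claim. By Lemma~\ref{lem:properties}\,(c), it remains to reach centred polygons by finitely many such cuts.

Rotate the polygon so that no two vertices lie on a vertical line. Cut along the vertical lines through all vertices except the leftmost and the rightmost one. The pieces are triangles and trapezoids with two vertical sides. By further vertical cuts, make the trapezoids so narrow that each has a horizontal chord joining interior points of its vertical sides. Cut along these chords. Only triangles and right trapezoids remain, and they are centred by Lemma~\ref{lem:examples}.
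\end{proof}

\subsection{A field of symmetric operators}\label{subsec:field}
From now on let $d\geq3$, and assume that Theorem~\ref{theo:main} holds in all dimensions less than $d$. An operator is called \emph{scalar} if it is a multiple of the identity.

\begin{lemma}\label{lem:split}
Let $A$ be a non-scalar symmetric operator on $\R^d$. Every regular system $g$ on $\R^d$ whose gradients are all eigenvectors of $A$ is robust.
\end{lemma}
\begin{proof}
We may assume $P(g)\neq\varnothing$. Let $E$ be an eigenspace of $A$. Then $0<\dim E<d$, and every gradient lies in $E$ or in $E^\perp$. Up to the order of its coordinates, $g$ is therefore the product of a system on $E$ and a system on $E^\perp$. Both are regular because $g$ is regular and $P(g)\neq\varnothing$. Apply the induction hypothesis and Lemma~\ref{lem:properties}\,(b).
\end{proof}

Fix a regular system $f:\R^d\to\R^m$ with $P:=P(f)\neq\varnothing$. For a vertex $v$ of $P$, put $J_v=\{j:f_j(v)=0\}$. This set has $d$ elements. Choose $\rho>0$ such that the closed balls of radius $2\rho$ around the vertices are pairwise disjoint, and $f_j>0$ on the ball around $v$ for all $j\notin J_v$. Inside this ball, $P$ coincides with the cone $\{f_j\geq0,\ j\in J_v\}$. Define
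$$
\Sigma_v=\{x\in P:\|x-v\|=\rho\},\qquad
K=\{x\in P:\|x-v\|\geq\rho\text{ for all vertices }v\}.
$$

\begin{lemma}\label{lem:field}
There is a continuous field $A(x)$, $x\in K$, of symmetric operators such that
\begin{itemize}[itemsep=0pt]
\item[(a)] $A(x)\nabla f_j=0$ whenever $f_j(x)=0$;
\item[(b)] for $x\in\Sigma_v$, the operator $A(x)$ is a positive multiple of $(x-v)(x-v)^\top$;
\item[(c)] $A(x)$ is not scalar for any $x\in K$.
\end{itemize}
\end{lemma}
\begin{proof}
With $v$ and $v'$ running through the vertices, define non-negative functions on $K$ by
$$
\psi_v(x)=\prod_{j\notin J_v}f_j(x)\prod_{v'\neq v}(\|x-v'\|-\rho),\qquad
\varphi(x)=\prod_{j=1}^mf_j(x)\prod_{v'}(\|x-v'\|-\rho).
$$
For a symmetric operator $S$ to be chosen below, put
$$
A(x)=A_0(x)+\varphi(x)S,\qquad A_0(x)=\sum_v\psi_v(x)(x-v)(x-v)^\top.
$$
If $f_j(x)=0$, then $\varphi(x)=0$, and $\psi_v(x)\neq0$ is possible only if $f_j(v)=0$. In that case $\langle x-v,\nabla f_j\rangle=0$. This proves (a). On $\Sigma_v$ we have $\psi_v>0$, while $\varphi$ and the other $\psi_{v'}$ vanish. This proves (b), and also (c) on $\Sigma_v$.

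Let $x\in K\cap\partial P$ lie on no $\Sigma_v$. For a vertex $v$ of the smallest face containing $x$ we have $\psi_v(x)>0$. So $A(x)=A_0(x)$ is non-zero. It is singular by (a), hence not scalar.

The remaining points of $K$ form an open set $\Omega$ on which $\varphi>0$. If $A(x)$ is scalar for some $x\in\Omega$, then $S$ lies in the image of the smooth map
$$
\Omega\times\R\ni(x,\lambda)\mapsto(\lambda I-A_0(x))/\varphi(x).
$$
The domain has dimension $d+1$, whereas the symmetric operators form a space of dimension $d(d+1)/2>d+1$. Thus the image has measure zero, and we choose $S$ outside it.
\end{proof}

\subsection{Bricks and cells}\label{subsec:bricks}
Let $s>0$ be sufficiently small in terms of $d$ and $\rho$. For every vertex $v$, choose a maximal subset $Z_v\subseteq\Sigma_v$ with mutual distances at least $s$. Extend $\bigcup_vZ_v$ to a maximal such subset $Z\subseteq K$. Every point of $\Sigma_v$ is at distance less than $s$ from $Z_v$, and the same holds for $K$ and $Z$. Order the finite set $Z$ so that the points of $\bigcup_vZ_v$ come first.

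For $z\in Z$, choose an orthonormal basis $e_{z,1},\ldots,e_{z,d}$ of eigenvectors of $A(z)$. If $z\in Z_v$, take $e_{z,1}=(z-v)/\rho$, which is possible by Lemma~\ref{lem:field}\,(b). Given parameters $r_{z,k}^\pm\in[2,3]$, define the $2d$ \emph{walls} of $z$ as the affine functions
\begin{equation}\label{eq:walls}
w_{z,k}^\pm(x)=s\,r_{z,k}^\pm\,\theta_{z,k}(x)\mp\langle x-z,e_{z,k}\rangle,\qquad 1\leq k\leq d,
\end{equation}
where
$$
\theta_{z,k}(x)=
\begin{cases}
\langle x-v,e_{z,1}\rangle/\rho,&\text{if }z\in Z_v\text{ and }k\geq2,\\
1,&\text{otherwise.}
\end{cases}
$$
The \emph{brick} $B_z$ is defined as follows.
\begin{itemize}
\item If $z$ lies in no $Z_v$, then $B_z$ is the box on which all $2d$ walls are non-negative.
\item If $z\in Z_v$, then $B_z$ is the set on which all walls except $w_{z,1}^-$ are non-negative. We call it a \emph{spike} at $v$. Its \emph{side walls} $w_{z,k}^\pm$, $k\geq2$, vanish at $v$, so it is a pyramid with apex $v$. We call $w_{z,1}^+$ its \emph{cap} and $B_z\cap\{w_{z,1}^-\leq0\}$ its \emph{tail}.
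\end{itemize}
The walls used to define $B_z$ are its \emph{defining walls}. Put $L=18\sqrt d$.

\begin{lemma}\label{lem:bricks}
For all small $s$ and all values of the parameters, the following hold.
\begin{itemize}
\item[(a)] Every point of $P$ which is not a vertex is interior to some brick. The spikes at $v$ cover $P\cap\{\|x-v\|\leq\rho\}$ and lie in the ball of radius $2\rho$ around $v$.
\item[(b)] If $\|z-z'\|>Ls$, then either $B_z\cap B_{z'}=\varnothing$, or both bricks are spikes at the same vertex $v$ and $B_z\cap B_{z'}=\{v\}$.
\item[(c)] The cap of every spike at $v$ is positive on the tail of every spike at $v$.
\end{itemize}
\end{lemma}
\begin{proof}
For a point $x$ of a spike $B_z$ at $v$, write $x-v=te_{z,1}+u$ with $u\perp e_{z,1}$. Then
\begin{equation}\label{eq:spike}
0\leq t\leq\rho+3s,\qquad \|u\|\leq3\sqrt d\,st/\rho\leq6\sqrt d\,s.
\end{equation}

(a) If $s\leq\rho/2$, all walls of $z$ are positive on the open ball of radius $s$ around $z$. So $K$ is covered by interiors of bricks, and $\Sigma_v$ by interiors of spikes at $v$. Every point of $P$ within distance $\rho$ of $v$ lies on a segment from $v$ to $\Sigma_v$, which gives the covering statements. The last statement follows from~\eqref{eq:spike}.

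(b) A box lies within distance $3\sqrt d\,s$ of its point $z$, which settles the case of two boxes. If a point $x$ of a spike $B_z$ at $v$ also lies in a box $B_{z'}$, then $\|x-v\|\geq\rho-3\sqrt d\,s$. By~\eqref{eq:spike}, $|t-\rho|\leq9\sqrt d\,s$. Hence $\|x-z\|\leq15\sqrt d\,s$ and $\|z-z'\|\leq Ls$. If two spikes at $v$ share a point other than $v$, consider the point at distance $\rho$ from $v$ on the same ray. It is within $6\sqrt d\,s$ of both $z$ and $z'$. Spikes at different vertices are disjoint by (a).

(c) On a tail we have $t\leq\rho$, so $\|x-v\|^2\leq\rho^2+9ds^2<(\rho+2s)^2$ for small $s$. Every cap at $v$ is at least $\rho+2s-\|x-v\|$.
\end{proof}

Let $N(z)$ be the set of all $z'\in Z$ which precede $z$ and satisfy $\|z-z'\|\leq Ls$. It has at most $(2L+1)^d$ elements, and $N(z)\subseteq Z_v$ if $z\in Z_v$. Let $W(z)$ be the list of defining walls of the bricks $B_{z'}$, $z'\in N(z)$. A choice of signs $\sigma:W(z)\to\{-1,1\}$ is \emph{admissible} if each of these bricks has a defining wall $w$ with $\sigma(w)=-1$. For admissible $\sigma$, define the system
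$$
g_{z,\sigma}=\bigl(f;\ \ w_{z,k}^\pm,\ 1\leq k\leq d;\ \ \sigma(w)w,\ w\in W(z)\bigr).
$$
It contains all $2d$ walls of $z$, also when $B_z$ is a spike. If $z\in Z_v$, define in addition the \emph{tail cell}
$$
C_{z,\sigma}=\{x\in P\cap B_z:\ w_{z,1}^-(x)\leq0,\ \ \sigma(w)w(x)\geq0\text{ for all }w\in W(z)\}.
$$

\begin{definition}\label{def:good}
A point $z\in Z$ is \emph{good} if the following hold for every admissible $\sigma$:
\begin{itemize}[itemsep=0pt]
\item[(i)] the system $g_{z,\sigma}$ is robust;
\item[(ii)] if $z\in Z_v$, then $C_{z,\sigma}$ is contained in $\{v\}$ or can be dissected into centred $d$-simplices.
\end{itemize}
\end{definition}

\subsection{Assembling a pattern}\label{subsec:assembly}

\begin{proposition}\label{prop:assembly}
If every $z\in Z$ is good, then $f$ is robust.
\end{proposition}
\begin{proof}
We lift the cells to $\R^m$ and verify the assumptions of Lemma~\ref{lem:local}.

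\step{Step 1: Lifting.}
For a vertex $v$ and $y\in\R^m$, let $X_v(y)\in\R^d$ be the unique point with $f_j(X_v(y))=y_j$ for all $j\in J_v$. The map $X_v$ is affine, and $X_v\circ f$ is the identity. Put $X_z=X_v$ for $z\in Z_v$. For all other $z$, put $X_z=X_{v_0}$ with some fixed vertex $v_0$. Let $\widehat B_z=X_z^{-1}(B_z)$, and let $\widehat w=w\circ X_z$ for each wall $w$ of $z$.

Our family contains two kinds of maps. For each $z$ and each admissible $\sigma$, we take
$$
G_{z,\sigma}(y)=\bigl(y;\ \ \widehat w_{z,k}^\pm(y),\ 1\leq k\leq d;\ \ \sigma(w)\widehat w(y),\ w\in W(z)\bigr).
$$
Then $G_{z,\sigma}\circ f=g_{z,\sigma}$ is robust. Next, dissect each tail cell at $v$ which is not contained in $\{v\}$ into centred simplices. For each such simplex $S$, with barycentric coordinate map $\beta_S$, we take
$$
T_S(y)=\bigl(\beta_S(X_v(y));\ \ y_j,\ j\notin J_v\bigr).
$$
Since $S\subseteq P$, we have $\{T_S\geq0\}=\R^m_+\cap X_v^{-1}(S)$. The system $T_S\circ f$ is centred, because the functions $f_j$, $j\notin J_v$, are positive on $S$.

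\step{Step 2: Covering.}
The sets $\widehat B_z$ cover a neighbourhood of $f(P)$ in $\R^m_+$. Near $f(x)$, where $x\in P$ is not a vertex, this is clear from Lemma~\ref{lem:bricks}\,(a). If $y\in\R_+^m$ is close to $f(v)$, then $X_v(y)$ is a point of $P$ close to $v$, and so it lies in a spike at $v$.

Now let $y\in\R^m_+$ lie in some $\widehat B_z$, and take the first such $z$. Each earlier brick has a defining wall $w$ with $\widehat w(y)<0$. Hence there is an admissible $\sigma$ with $\sigma(w)\widehat w(y)\geq0$ for all $w\in W(z)$. If $\widehat w_{z,1}^-(y)\geq0$, then $G_{z,\sigma}(y)\geq0$. Otherwise $z\in Z_v$ for some $v$. The point $x=X_v(y)$ lies in $B_z$ and satisfies $f_j(x)\geq0$ for $j\in J_v$, so it lies in $P$. Since $N(z)\subseteq Z_v$, all walls in $W(z)$ were lifted by $X_v$, and thus $x\in C_{z,\sigma}$. If $x\neq v$, then $x$ lies in one of the simplices $S$, and $T_S(y)\geq0$.

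For the case $x=v$, apply the same argument to $f(x')$, where $x'\in P\setminus\{v\}$ is close to $v$. The first brick containing $x'$ is a spike at $v$, and $w_{z,1}^-(x')<0$. So the finitely many simplices at $v$ cover a punctured neighbourhood of $v$ in $P$. One of them, say $S$, contains $v$, and again $T_S(y)\geq0$.

\step{Step 3: Disjointness.}
Let $\Omega_{z,\sigma}\subseteq\widehat B_z$ be the set on which the lifted defining walls of $B_z$ and all $\sigma(w)\widehat w$, $w\in W(z)$, are positive. For a simplex $S$ in the dissection of $C_{z,\sigma}$,
$$
\{G_{z,\sigma}>0\}\subseteq\Omega_{z,\sigma}\cap\{\widehat w_{z,1}^->0\},\qquad
\{T_S>0\}\subseteq\Omega_{z,\sigma}\cap\{\widehat w_{z,1}^-<0\}.
$$
The second inclusion holds because a non-constant affine function which is non-negative on $S$ is positive in its interior. Different simplices in this dissection give disjoint sets $\{T_S>0\}$. It remains to show that the sets $\Omega_{z,\sigma}$ are pairwise disjoint near $f(P)$.

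For fixed $z$ and different $\sigma$ this is clear. Let $z'$ precede $z$. If $z'\in N(z)$, then $\Omega_{z,\sigma}$ misses $\widehat B_{z'}$ by admissibility. Otherwise Lemma~\ref{lem:bricks}\,(b) leaves two cases. If both bricks are spikes at $v$ meeting only in $v$, then $\Omega_{z,\sigma}$ and $\Omega_{z',\sigma'}$ lie in the preimages under $X_v$ of their disjoint interiors. If the bricks are disjoint, then the closed set $\widehat B_z\cap\widehat B_{z'}$ misses $f(P)$, and we remove it from our neighbourhood.

\medskip
Lemma~\ref{lem:local} now shows that $f$ is robust.
\end{proof}

\subsection{Random walls}\label{subsec:random}
For each small $s$, fix the set $Z$, its order and the bases $(e_{z,k})$. Let the parameters $r_{z,k}^\pm$ be independent and uniformly distributed on $[2,3]$. Being good is a Borel condition on the parameters. Indeed, (i) in Definition~\ref{def:good} is open by Lemma~\ref{lem:properties}\,(a), and (ii) is semialgebraic for each fixed number of simplices.

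\begin{proposition}\label{prop:random}
We have $\max_{z\in Z}\mathbb P[z\text{ is not good}]\to0$ as $s\downarrow0$.
\end{proposition}
\begin{proof}
Let $s_n\downarrow0$, and let $z_n$ be a point of the set $Z$ chosen for $s_n$. It suffices to find a subsequence along which $\mathbb P[z_n\text{ is not good}]\to0$.

\step{Step 1: Rescaling.}
Let $U_n$ be the orthogonal matrix with columns $e_{z_n,1},\ldots,e_{z_n,d}$. Substitute $x=z_n+s_nU_n\xi$, and divide all walls and all $f_j$ by $s_n$. This does not affect robustness or centredness. After passing to a subsequence, we may assume the following.
\begin{itemize}[itemsep=0pt]
\item We have $z_n\to x_*\in K$ and $U_n\to U$.
\item The sets $\{z_n\}\cup N(z_n)$ have the same cardinality. After enumerating them, with $z_n$ first, the type of each brick (a box, or a spike at a given vertex) does not depend on $n$. The rescaled positions of these points converge, and so do their bases.
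\item For each $j$, the numbers $f_j(z_n)/s_n$ converge in $[0,\infty]$.
\end{itemize}
We identify the parameters of the points in $\{z_n\}\cup N(z_n)$ with a single random vector $r$, independent of $n$.

Put $A_*=U^{-1}A(x_*)U$. This operator is not scalar. By continuity of $A$, the limits of the rescaled bases consist of eigenvectors of $A_*$. For a point $z'$ in our set, the functions $\theta_{z',k}$ converge to $1$ in the variable $\xi$. By~\eqref{eq:walls}, each rescaled wall therefore converges to a function
\begin{equation}\label{eq:limit}
\xi\mapsto r_i\mp\langle\xi-\zeta,e\rangle.
\end{equation}
Here $e$ is a unit eigenvector of $A_*$, neither $\zeta$ nor $e$ depends on $r$, and each wall has its own coordinate $r_i$ of $r$.

Let $J$ be the set of indices for which $f_j(z_n)/s_n$ has a finite limit. For $j\in J$, the rescaled function $f_j$ converges, and $f_j(x_*)=0$. The limiting gradients for $j\in J$ are linearly independent because $f$ is regular. They lie in the kernel of $A_*$ by Lemma~\ref{lem:field}\,(a). For $j\notin J$, the rescaled function $f_j$ is eventually positive on any given bounded set.

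\step{Step 2: General position.}
Consider the limit functions~\eqref{eq:limit} together with the limits of $f_j$, $j\in J$. Call $r$ \emph{generic} if every subfamily with a common zero has linearly independent gradients.

Almost every $r$ is generic. To see this, take a subfamily with dependent gradients and fix a non-trivial linear relation between them. It involves at least one wall, since the gradients for $j\in J$ are independent. If the subfamily has a common zero, then its constant terms satisfy the same relation. This is a non-trivial affine equation for $r$, and there are only finitely many subfamilies.

Fix a generic $r$. We show that $z_n$ is good for all large $n$. By dominated convergence, this proves the proposition. As there are finitely many choices of signs, we may also fix $\sigma$.

\step{Step 3: Condition (i).}
Omit the coordinates $f_j$, $j\notin J$, from the rescaled system $g_{z_n,\sigma}$. The remaining coordinates converge. The limit is a system, because it contains the $2d$ walls of a box, and it is regular, because $r$ is generic. Its gradients are eigenvectors of $A_*$, so it is robust by Lemma~\ref{lem:split}. By Lemma~\ref{lem:properties}\,(a), the truncated systems are robust for large $n$. Their polytopes are uniformly bounded, so the omitted coordinates are eventually positive on them. By Lemma~\ref{lem:properties}\,(d), $g_{z_n,\sigma}$ is robust for large $n$.

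\step{Step 4: Condition (ii).}
Suppose that $z_n\in Z_v$. If $\sigma$ assigns a minus sign to a cap, then $C_{z_n,\sigma}$ is empty by Lemma~\ref{lem:bricks}\,(c). Assume that it does not. In the variable $\xi$, the tail is a pyramid with apex
$$
v=(-\rho/s_n,0,\ldots,0),
$$
and its base lies in the hyperplane $\Pi=\{\xi_1=-r_{z_n,1}^-\}$, which does not depend on $n$. The caps and the functions $f_j$, $j\notin J_v$, are positive on the tail. All side walls and all $f_j$, $j\in J_v$, vanish at $v$. Consequently, $C_{z_n,\sigma}$ is the convex hull of $v$ and $D_n:=C_{z_n,\sigma}\cap\Pi$.

For large $n$ we have $D_n=P(h^{(n)})$, where the system $h^{(n)}$ on $\Pi$ consists of the restrictions of the following functions: the $f_j$ with $j\in J$, the side walls of $z_n$, and the $\sigma(w)w$ for the side walls $w\in W(z_n)$. These systems converge to a system $h$ on $\Pi$. Any limit functions which vanish at a point of $\Pi$ have a common zero with the limit of $w_{z_n,1}^-$. Since $r$ is generic, their restrictions to $\Pi$ have independent gradients. So $h$ is regular. It is robust by the induction hypothesis, as $\dim\Pi=d-1$.

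If $P(h)$ is empty, then $D_n$ is empty for large $n$ by Lemma~\ref{lem:stable}, and $C_{z_n,\sigma}=\{v\}$. Otherwise Lemma~\ref{lem:properties}\,(a) dissects $D_n$ into a fixed number of simplices, which converge to orthoschemes in $\Pi$. These are centred by Lemma~\ref{lem:examples}. The pyramids with apex $v$ over the simplices in $D_n$ dissect $C_{z_n,\sigma}$. They are centred for large $n$ by Lemma~\ref{lem:needle}.
\end{proof}

\subsection{Proof of Theorem~\ref{theo:main}}\label{subsec:end}
We use the Lov\'asz local lemma in the following form~\cite[Corollary~5.1.2]{AS}. Suppose that each of finitely many events has probability at most $p$ and is mutually independent of all but at most $D$ of the others. If $\mathrm ep(D+1)\leq1$, then with positive probability none of the events occurs.

\begin{proof}[Proof of Theorem~\ref{theo:main}]
The cases $d\leq2$ are covered by Proposition~\ref{prop:plane}. Let $d\geq3$, assume the theorem in lower dimensions, and let $f$ be a regular system on $\R^d$. We may assume $P(f)\neq\varnothing$ and carry out the construction of Sections~\ref{subsec:field}--\ref{subsec:random}.

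The event that $z$ is not good is determined by the parameters of $z$ and of the points in $N(z)$. It is therefore mutually independent of the corresponding events for all $z'$ with $\|z-z'\|>2Ls$. Since the points of $Z$ have mutual distances at least $s$, this leaves at most $D=(4L+1)^d$ exceptions. This number does not depend on $s$. By Proposition~\ref{prop:random}, we can choose $s$ so small that each of the events has probability at most $1/(\mathrm e(D+1))$. The local lemma gives parameters for which every $z\in Z$ is good. By Proposition~\ref{prop:assembly}, $f$ is robust.
\end{proof}

\end{document}
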